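\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=.9in]{geometry}

\newcommand{\cC}{\mathcal C}\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}\newcommand{\cI}{\mathcal I}\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}\newcommand{\cM}{\mathcal M}\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}\newcommand{\cQ}{\mathcal Q}\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}\newcommand{\cT}{\mathcal T}\newcommand{\cW}{\mathcal W}
\newcommand{\gE}{\mathfrak E}\newcommand{\gT}{\mathfrak T}
\newcommand{\ga}{\mathfrak a}\newcommand{\gb}{\mathfrak b}
\newcommand{\sH}{\mathsf H}\newcommand{\sL}{\mathsf L}
\newcommand{\vm}{\boldsymbol m}\newcommand{\vk}{\boldsymbol k}
\newcommand{\one}{\boldsymbol 1}
\newcommand{\iR}{\sqrt{-1}\,\mathbb R}
\newcommand{\del}{\partial}\newcommand{\delbar}{\overline{\partial}}
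\newcommand{\Zt}{\widetilde Z}\newcommand{\Tt}{\widetilde{\mathcal T}}
\DeclareMathOperator{\Gr}{Gr}\DeclareMathOperator{\DR}{DR}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ker}{Ker}\DeclareMathOperator{\Image}{Im}
\DeclareMathOperator{\Real}{Re}\DeclareMathOperator{\rank}{rank}
\newcommand{\pf}{\noindent{\bf Proof}\hspace{.1in}}
\newcommand{\qed}{\hfill\mbox{\rule{1.2mm}{3mm}}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{rem}[thm]{Remark}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{df}[thm]{Definition}
\newtheorem{assumption}[thm]{Assumption}

\begin{document}

\title{Wild twistor $\cD$-modules and semisimple holonomic $\cD$-modules\\ on K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Mochizuki proved the Hard Lefschetz Theorem for proper push-forwards of regular polarized pure twistor $\cD$-modules on K\"ahler manifolds. We remove the regularity assumption. We also prove that a good meromorphic flat bundle on a compact K\"ahler manifold is semisimple if and only if it has an adapted pluri-harmonic metric. Together, these results give the K\"ahler version of Kashiwara's conjecture: semisimplicity of the push-forward, the decomposition theorem and the Hard Lefschetz Theorem hold for all semisimple holonomic $\cD$-modules on compact K\"ahler manifolds.
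\end{abstract}

\section{Introduction}

\subsection{Hard Lefschetz Theorem for holonomic $\cD$-modules}

Let $f:X\to Y$ be a morphism of complex projective manifolds, and let $M$ be a semisimple holonomic $\cD_X$-module. Kashiwara \cite{Kas} conjectured that the modules $f_\dagger^jM$ are semisimple and satisfy the Hard Lefschetz Theorem. This was proved by Sabbah \cite{Sab05} for flat bundles, and by Mochizuki for regular modules \cite{M07} and then in general \cite{M11}. The proof has two halves.
\begin{description}
\item[(I)] The Hard Lefschetz Theorem holds for the push-forward of a polarized wild pure twistor $\cD$-module by a projective morphism.
\item[(II)] A holonomic $\cD$-module on a projective manifold is semisimple if and only if it underlies a polarizable $\iR$-wild pure twistor $\cD$-module.
\end{description}
Both halves rely on hyperplane sections. In \cite[Theorem 1.7]{M22}, Mochizuki extended (I) to K\"ahler manifolds for \emph{regular} twistor $\cD$-modules. We extend both (I) and (II) to K\"ahler manifolds, with arbitrary irregular singularities.

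\subsection{Main results and some consequences}

\subsubsection{Wild pure twistor $\cD$-modules}

\begin{thm}\label{thm;HL}
Let $f:X\to Y$ be a morphism of complex manifolds, and let $\omega$ be a K\"ahler class on $X$. Let $(\cT,\cS)$ be a polarized wild pure twistor $\cD$-module of weight $w$ on $X$, with support proper over $Y$.
\begin{description}
\item[(a)] $f^j_\dagger\cT$ is a wild pure twistor $\cD$-module of weight $w+j$. It is $\iR$-wild if $\cT$ is.
\item[(b)] For $j\geq0$, the morphism $L_\omega^j:f_\dagger^{-j}\cT\to f_\dagger^j\cT\otimes\boldsymbol T(j)$ is an isomorphism, and $(-1)^jf_\dagger\cS\circ L_\omega^j$ polarizes the kernel of $L_\omega^{j+1}$ in $f_\dagger^{-j}\cT$.
\end{description}
\end{thm}

The statement is local on $Y$. Hence it suffices that $\omega$ be K\"ahler over each member of an open covering of $Y$. In the course of the proof, we identify the Dolbeault complex of the twistor $\cD$-module of an unramifiedly good wild harmonic bundle with its $L^2$-Dolbeault complex (Theorem \ref{thm;L2}).

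\subsubsection{Pluri-harmonic metrics}

\begin{thm}\label{thm;metric}
Let $X$ be a compact K\"ahler manifold with a simple normal crossing hypersurface $H$. A good meromorphic flat bundle on $(X,H)$ is semisimple if and only if it has a pluri-harmonic metric which is adapted in the sense of Definition {\rm\ref{df;adapted}}. The resulting harmonic bundle is $\iR$-wild.
\end{thm}

This yields (II) on compact K\"ahler manifolds, and more generally for modules whose supports are in Fujiki's class $\cC$ (Theorem \ref{thm;corr}).

\subsubsection{Kashiwara's conjecture on K\"ahler manifolds}

\begin{thm}\label{thm;Kas}
Let $f:X\to Y$ and $\omega$ be as in Theorem {\rm\ref{thm;HL}}. Let $M$ be a semisimple holonomic $\cD_X$-module with compact support.
\begin{description}
\item[(a)] Each $f^j_\dagger M$ is semisimple, and $f_\dagger M\simeq\bigoplus_j f_\dagger^jM[-j]$.
\item[(b)] $\omega^j:f_\dagger^{-j}M\to f_\dagger^jM$ is an isomorphism for $j\geq0$.
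\item[(c)] Let $t$ be a holomorphic function on an open subset of $X$ whose zero set meets the support of $M$ in a compact set. Then the graded module $\Gr^W\psi_tM$ of the monodromy weight filtration is semisimple.
\end{description}
\end{thm}

\begin{rem}
Neither the K\"ahler condition nor the compactness can simply be omitted, even for $M=\cO_X$. The decomposition fails for the elliptic fibration of a Hopf surface. Semisimplicity fails for a family of elliptic curves over a punctured disc with non-trivial unipotent monodromy.
\qed
\end{rem}

\subsection{Related works}

The closest works are \cite{M22} and \cite{M11}, and we use both. The former treats regular modules on K\"ahler manifolds. The latter treats wild modules, introduced in \cite{Sab09}, for projective morphisms and relatively ample classes. The study of proper K\"ahler morphisms in this framework goes back to Saito \cite{Sai90}. Shentu and Zhao \cite{SZ} obtained Theorem \ref{thm;Kas} (b) when $M$ is regular and $Y$ is a point.

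Theorem \ref{thm;metric} is due to Corlette \cite{Cor} if $H=\emptyset$, to Sabbah \cite{Sab99} on curves (see also \cite{BB}), and to Mochizuki \cite{M11} on projective manifolds. The regular case was studied by Jost and Zuo \cite{JZ}, who also considered K\"ahler manifolds, and in \cite{M07,DM} on quasi-projective manifolds. To pass from Theorem \ref{thm;metric} to holonomic modules, we need Kedlaya's resolution of turning points on complex analytic varieties \cite{Ked}.

\subsection{An outline of the proof}

\subsubsection{Theorem \ref{thm;HL}}

The method of \cite{M22} compares the twistor de Rham complex with an $L^2$-complex for all values of the twistor parameter $\lambda$. In the wild case, Stokes structures intervene for $\lambda\neq0$. We do not prove such a comparison for $\lambda\neq0$, and we do not need it.

Instead, we observe that a compact K\"ahler manifold of dimension at least two which carries a non-tame wild harmonic bundle admits, after an alteration, a non-trivial fibration. By induction on the dimension, the cohomology is then pure, and it is polarized by \emph{one} K\"ahler class. Once purity is known, the Lefschetz property for the other K\"ahler classes can be tested at $\lambda=0$. There the irregular part is acyclic, and the local results of \cite{M22} can be glued. The acyclicity is familiar from the case of curves \cite{M11,Sab09}. The induction is Saito's \cite{Sai88}, and the descent from the alteration is a shortened form of the argument of \cite[\S6.3]{M22}.

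\subsubsection{Theorem \ref{thm;metric}}

We follow the scheme of Donaldson, Uhlenbeck--Yau and Simpson \cite{Sim88}, with an exhaustion by compact domains as in \cite{M20}. The new point is the initial metric. We construct it from the Stokes structure, in any dimension, so that its pseudo-curvature is bounded \emph{and has a bounded primitive} with respect to a Poincar\'e like metric. The primitive forces the harmonic metric to be pluri-harmonic. No reduction to surfaces and no perturbation of parabolic weights is needed.

\section{Preliminary}

\subsection{Some notation}

For $\cR$-triples, polarizations and signs, we follow \cite[\S7]{M22}. Tate twists are omitted from now on. A \emph{polarized module} means a polarized wild pure twistor $\cD$-module in the sense of \cite[Chapter 17]{M11}. For $\cT=(\cM',\cM'',C)$, the underlying $\cD$-module is $\Xi(\cT)=\cM''/(\lambda-1)\cM''$.

If $\cT$ has compact support, $\sH^j(\cT)$ denotes its $j$-th push-forward to a point. We say that a real $(1,1)$-class $\omega$ \emph{polarizes} $\sH(\cT)=\bigoplus\sH^j(\cT)$ if (a) and (b) of Theorem \ref{thm;HL} hold for the map to a point. Pure twistor structures of a fixed weight form a category equivalent to that of finite dimensional vector spaces. So, given purity, this is a condition of Hermitian linear algebra.

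Let $H$ be a simple normal crossing hypersurface of $X$. Around $P\in X$ we use coordinates centred at $P$ with $H=\{z_1\cdots z_\ell=0\}$, where $\ell=0$ is allowed. For $J\subset\{1,\dots,\ell\}$, let $\one_J\in\mathbb R^\ell$ be its characteristic vector. Forms on $X\setminus H$ are measured with a Poincar\'e like metric.

\subsection{Wild harmonic bundles}

A finite set of germs $\ga\in\cO_X(*H)_P$, taken modulo $\cO_{X,P}$, is \emph{good} if the following holds. Each non-zero $\ga$, and each difference $\ga-\gb$ of distinct elements, is $z^{-\vm}$ times a unit with $\vm\in\mathbb Z_{\geq0}^\ell\setminus\{0\}$. Moreover the exponents $\vm(\ga,\gb)$ of the differences are totally ordered.

A harmonic bundle $(E,\theta,h)$ on $X\setminus H$ is \emph{unramifiedly good wild} if, near each point, $(E,\theta)=\bigoplus(E_\ga,\theta_\ga)$, where $\ga$ runs through a good set and $\theta_\ga-d\ga$ is tame. It is \emph{good wild} if this holds after a local ramified covering, and \emph{wild} if it becomes good wild on a projective modification. It is \emph{$\iR$-wild} if, in addition, the eigenvalues of the residues are purely imaginary.

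Let $E$ be unramifiedly good wild. Let $\cP_*E$ be the filtered bundle defined by growth orders. Near $\lambda=0$, it extends to a filtered family $\cQ_*\cE$ of $\lambda$-flat bundles, with connection $\mathbb D$. The associated polarized module $\gT(E)$ has underlying $\cR$-module $\gE=\cR_X\cdot\cQ_{<\one}\cE\subset\cQ\cE$ \cite[Chapter 12]{M11}. If $E$ is tame, these are the objects used in \cite{M22}. We need the reduction from wild to tame.

\begin{prop}[{\cite[Chapter 11]{M11}}]\label{prop;model}
Near $P$, we have $\cP_*E=\bigoplus\cP_*E_\ga$, and $\theta_\ga-d\ga$ is logarithmic. This lifts to a flat decomposition of the formal completion of $\cQ_*\cE$ at $(0,P)$, with $\mathbb D-d\ga$ logarithmic on the summand $\ga$.

Moreover, there is a tame harmonic bundle $E'$ near $P$ whose filtered Higgs bundle is $\cP_*E_0$. The completion of $\cQ_*\cE'$ is isomorphic to the summand $\ga=0$, by an isomorphism which is the identity at $\lambda=0$.
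\qed
\end{prop}

We call $E'$ the \emph{tame model} at $P$. It is the graded piece of index $0$ for the full Stokes filtration, and it may be zero.

\begin{lem}\label{lem;bounded}
{\rm(i)} Let $\phi$ be pluri-subharmonic on the complement of $H$ near $P$. If $\phi\leq C_\epsilon-\epsilon\sum_{i\leq\ell}\log|z_i|$ for every $\epsilon>0$, then $\phi$ is bounded above near $P$.

{\rm(ii)} A morphism between the filtered Higgs bundles of two unramifiedly good wild harmonic bundles is locally bounded on $X$.
\end{lem}
\pf
The function $\phi+\epsilon\sum\log|z_i|$ extends pluri-subharmonically across $H$. On a small polydisc, it is bounded by its maximum on the distinguished boundary. Letting $\epsilon\to0$, we obtain (i).

In (ii), the morphism is a holomorphic section $s$ of a harmonic bundle, with $\theta s=0$. Since the Chern curvature is $-[\theta,\theta^\dagger]$, the function $\log|s|$ is pluri-subharmonic. It satisfies the assumption of (i) by the weak norm estimate \cite[Chapter 21]{M11}.
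\qed

\subsection{Results on twistor $\cD$-modules}

\begin{thm}[{\cite[Chapters 18, 19]{M11}}]\label{thm;M11}
{\rm(i)} The conclusion of Theorem {\rm\ref{thm;HL}} holds for a projective morphism and a relatively ample class.

{\rm(ii)} Let $Z\subset X$ be an irreducible closed analytic subset. Restriction to a generic part identifies polarized modules of a given weight with strict support $Z$ and wild harmonic bundles generically defined on $Z$. This respects the $\iR$-wild condition.
\qed
\end{thm}

\subsubsection{Saito's inductive step}

\begin{prop}\label{prop;Saito}
Suppose that Theorem {\rm\ref{thm;HL}} holds for supports of dimension less than $n$. Then it holds if $\cT$ has an irreducible strict support $Z$ of dimension $n$ and $f_{|Z}$ is not constant.
\qed
\end{prop}

This is the argument of \cite[\S5.3]{Sai88} and \cite[\S6.3]{Sab05}, carried out for wild modules in \cite[Chapter 18]{M11}. One applies the hypothesis to the nearby cycles of $\cT$ along $t\circ f$, where $t$ is a local function on $Y$. Projectivity does not enter this step, and it is used for K\"ahler classes in the proof of \cite[Theorem 6.2]{M22}.

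\subsubsection{Leray filtrations}\label{subsection;Leray}

Suppose that $\cT$ has compact support and that the conclusion of Theorem \ref{thm;HL} holds for $g:X\to B$ and some class on $X$. We recall some consequences of Deligne's theorems \cite{Del68,Del94}; see \cite[\S6.4]{Sab05} and \cite[\S6.3]{M22}.

The push-forwards by $g$ of the underlying $\cR$-modules are the direct sums of their shifted cohomology modules. The Leray filtration $F_\bullet$ of $\sH^j(\cT)$ splits in the category of $\cR$-triples, and $\Gr^F_b\sH^j(\cT)=\sH^{j-b}(g_\dagger^b\cT)$. A $(1,1)$-class on $X$ maps $F_b$ to $F_{b+2}$, and a class coming from $B$ preserves $F_b$. The pairing vanishes on $F_b\times F_{b'}$ if $b+b'<0$. On the graded pieces, it is the pairing induced by $g_\dagger\cS$.

\subsubsection{Boundary morphisms}

Let $\sH$ be a finite dimensional graded space with an operator $L$ of degree $2$. It is a direct sum of strings $\langle v,Lv,\dots,L^kv\rangle$. The \emph{centre} of such a string is $\deg v+k$. Let $C_c\sH$ be the sum of the strings of centre at most $c$. In degree $j$, it is the step $W(L)_{c-j}$ of the monodromy weight filtration. Hence it is canonical, and an $L$-linear map of degree $d$ sends $C_c$ to $C_{c+d}$. We have
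\begin{equation}\label{eq;centre}
\sum_c c\,\dim\Gr^C_c\sH=\sum_j j\,\dim\sH^j .
\end{equation}
The Lefschetz property for $L$ means that $\Gr_c^C\sH=0$ for $c\neq0$.

\begin{prop}\label{prop;Gysin}
Let $\cT$ be the polarized module of a good wild harmonic bundle on a compact K\"ahler manifold. Let $D$ be an effective divisor, and set $\eta=-c_1(\cO(D))$.

{\rm(i)} There are a polarized module $(\cK,\cS_\cK)$ supported in $D$ and extensions
\[
0\to\cT\to\cT_1\to\cK\to0,\qquad 0\to\cK\to\cT_2\to\cT\to0
\]
with the following property. The boundary morphisms $\del_1:\sH^j(\cK)\to\sH^{j+1}(\cT)$ and $\del_2:\sH^j(\cT)\to\sH^{j+1}(\cK)$ satisfy $\del_1\del_2=-L_\eta$, $\del_2\del_1=-L_\eta$ and $\cS\circ\del_1=-\del_2^*\circ\cS_\cK$.

{\rm(ii)} Suppose that $\xi+\epsilon\eta$ polarizes $\sH(\cT)$ and $\sH(\cK)$ for all small $\epsilon>0$. Define $C_\bullet$ by $L_\xi$. Then $(\Gr^C\sH(\cT),L_\xi,L_\eta)$ is a polarized bi-graded Lefschetz twistor structure, and $\Gr^C\sH(\cT)=\Image\del_1\oplus\Ker\del_2$ for the morphisms induced on $\Gr^C$.
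\qed
\end{prop}

Part (i) is \cite[Lemmas 6.17, 6.18]{M22}, with $\cK$ the graded piece of $\cT[!D]$ of weight one less than that of $\cT$. Regularity plays no role in those two proofs. The polarization of $\cK$ is that of $P\Gr^W_0\psi_{t,-\delta}\cT$, transported by \cite[\S4.3]{MTM}, which covers wild modules. The formula for the compositions comes from \cite[\S6.6]{M22}, which is written for arbitrary holonomic modules.

Part (ii) is the linear algebra of \cite[Lemmas 6.20, 6.22, 6.23]{M22}. It combines \cite[Proposition 3.115]{M07} with Saito's lemma \cite[Proposition 2.1.19]{Sab05}.

\section{Dolbeault complexes and $L^2$-complexes}

\subsection{Statement}

Let $X$ be compact, and let $(E,\theta,h)$ be unramifiedly good wild on $(X,H)$. The restriction $\gE^0$ of $\gE/\lambda\gE$ to $\lambda=0$ is a module over $\Sym\Theta_X$. It is generated by the classes $[s]$ of the sections $s$ of $\cP_{<\one}E$. Let $\DR(\gE^0)=\gE^0\otimes\Omega_X^\bullet$ be its Koszul complex. Let $\cC_{L^2}(E)$ be the complex of sheaves on $X$ of $E$-valued forms $s$ such that $s$ and $(\delbar+\theta)s$ are $L^2$. Both are dg-modules over $\Omega_X^\bullet$, taken with the zero differential.

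\begin{thm}\label{thm;L2}
$\DR(\gE^0)$ and $\cC_{L^2}(E)$ are isomorphic in the derived category of dg-modules over $(\Omega_X^\bullet,0)$.
\end{thm}

We recall the form of this isomorphism in the tame case. Let $p:\widehat X\to X$ be the proper map with contractible fibres which is denoted by $p_1$ in \cite[\S5.1]{M22}. The fibre over $P$ is stratified by the chains $K_1\subsetneq\dots\subsetneq K_m=\{1,\dots,\ell\}$ of non-empty sets. Let $\cL(E)$ be the $L^2$-complex on $\widehat X$. Then $Rp_*\cL(E)=\cC_{L^2}(E)$ by \cite[Lemma 5.6]{M22}, whose proof uses only cut-off functions.

For tame $E$, let $\cW(E)$ be the complex $\cW\cC^\bullet_{\rm tw}(\gE,0)$ on $\widehat X$ of \cite[\S5.2]{M22}. It comes with morphisms
\begin{equation}\label{eq;roof}
p^{-1}\DR(\gE^0)\longleftarrow\cW(E)\longrightarrow\cL(E).
\end{equation}
Both become isomorphisms after applying $Rp_*$ \cite[Lemma 4.21, Corollary 5.5, Theorem 5.7]{M22}. In the wild case, the tame models at different points are different harmonic bundles. Our task is to glue their diagrams (\ref{eq;roof}).

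\subsection{The nilpotent part at a point}

Set $f_i=\theta(z_i\del_i)$ for $i\leq\ell$, and $f_i=\theta(\del_i)$ for $i>\ell$. We split the germ of $\cP_*E_0$ according to the joint eigenvalues of the $f_i$ at $P$. By Hensel's lemma, the projectors are polynomials in the $f_i$ over $\cO_{X,P}$. Let $E^P$ be the summand for the eigenvalue $0$. We obtain a decomposition of germs of filtered Higgs bundles
\[
E=E^P\oplus\bigoplus_\nu E_\nu ,
\]
where the $E_\nu$ are the other summands of $E_0$ and the $E_\ga$ with $\ga\neq0$.

For each $\nu$, there is a logarithmic vector field $v_\nu$ such that $\theta(v_\nu)$ is an automorphism of $\cP_*E_\nu$. This is clear inside $E_0$. If $\ga$ is $z^{-\vm}$ times a unit, we take $z^{\vm}z_i\del_i$ with $m_i>0$.

Let $e_P$ be the projector onto $E^P$. It is independent of the coordinates. If $P'$ is close to $P$, then $v_\nu$ is still logarithmic at $P'$ and $\theta(v_\nu)$ is still invertible on $\cP_*E_\nu$. Hence
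\begin{equation}\label{eq;nest}
e_{P'}=e_{P'}e_P=e_Pe_{P'}\quad\text{near }P'.
\end{equation}
By Lemma \ref{lem;bounded}, $e_P$ acts on $\cL(E)$ near $p^{-1}(P)$, and $e_P\cL(E)=e_P\cL(E')$ for the tame model $E'$ at $P$.

\begin{lem}\label{lem;acyclic}
{\rm(i)} The rule $[s]\mapsto[e_Ps]$ defines a $\Sym\Theta_X$-linear projector $e_P$ of $\gE^0_P$. The rule $[s]\mapsto[s]$ defines a morphism $\gE'^{\,0}\to\gE^0$ near $P$, and it induces $e_P\gE'^{\,0}_P\simeq e_P\gE^0_P$.

{\rm(ii)} The kernel of $e_P$ is acyclic in $\DR(\gE^0)_P$, and in $\cL(E)_Q$ for $Q\in p^{-1}(P)$.
\end{lem}
\pf
Write $\gE^0_P$ as a quotient of $(\Sym\Theta_X\otimes\cP_{<\one}E)_P$, with kernel $N$. By Proposition \ref{prop;model} and the definition of $\gE$, the module $\widehat\cO_{X,P}\otimes N$ is the direct sum of its components indexed by $\ga$. Its component for $\ga=0$ is the corresponding module for $E'$. By faithful flatness, the same holds for $N$. By coherence over $\Sym\Theta_X$, the inclusion $\gE'^{\,0}_P\to\gE^0_P$ extends to a neighbourhood of $P$.

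For the same reason, $v[s]=[\theta(v)s]$ for $s\in\cP_{<\one}E_\ga$ whenever $\mathbb D_v$ preserves the formal lattice of index $\ga$. This applies to all logarithmic $v$ if $\ga=0$, and to $v_\nu$ if $\ga\neq0$. Thus the projectors of $E_0$ are realized by elements of $\Sym\Theta_X$, and (i) follows.

Since $\theta(v_\nu)^{-1}$ is a polynomial in $\theta(v_\nu)$, the field $v_\nu$ acts invertibly on the summand generated by $E_\nu$. If $\iota$ denotes contraction, $v_\nu^{-1}\iota_{v_\nu}$ is a contracting homotopy of its Koszul complex. On the $L^2$-complex, $\theta(v_\nu)^{-1}\iota_{v_\nu}$ is a contracting homotopy. It is bounded, by Lemma \ref{lem;bounded} and because logarithmic vector fields have bounded length.
\qed

\subsection{Description of the intermediate complex}

For $J\subset\{1,\dots,\ell\}$ and small $\epsilon>0$, we define germs at $P$ by
\[
I_J=\sum_{I\subset J}\theta(\del_I)\,\cP_{(1-\epsilon)\one_{J\setminus I}}E^P\ \subset\ \cP_{\one_J}E^P,
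\qquad \theta(\del_I)=\prod_{i\in I}\theta(\del_i).
\]
For $K\subset\{1,\dots,\ell\}$, let $I_{J,K}$ be the image of $I_J$ in $\cP_{\one_J}E/\sum_{i\in K}\cP_{\one_J-\epsilon\one_i}E$. Let $W(K)$ be the monodromy weight filtration of $\sum_{i\in K}f_i$ on the module $I_{J,K}$. We set $k(J,K)=|K|-1-|K\cap J|$.

\begin{lem}\label{lem;explicit}
Suppose that $E$ is tame. Let $Q\in p^{-1}(P)$ lie in the stratum $(K_1,\dots,K_m)$. The right arrow of {\rm(\ref{eq;roof})} identifies $e_P\cW(E)_Q$ with
\[
\bigoplus_J\bigl\{s\in I_J\ \big|\ s\text{ maps to }W(K_i)_{k(J,K_i)}I_{J,K_i}\text{ for all }i\bigr\}\,dz_J\otimes\textstyle\bigwedge^\bullet\langle dz_{\ell+1},\dots,dz_n\rangle .
\]
The left arrow sends a coefficient $\sum\theta(\del_I)s_I$ to $\sum\del_I[s_I]$. In particular, these data depend only on the filtered Higgs bundle $\cP_*E^P$. Moreover, $e_P\cW(E)_Q$ is stable under exterior product with holomorphic forms.
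\end{lem}
\pf
We use the notation of \cite[\S4]{M22} with $\Lambda=\{1,\dots,\ell\}$. Fix $J$, and set $\boldsymbol a=-\one_{\Lambda\setminus J}$. For $\cM$ underlying a good mixed twistor $\cD$-module, consider the stalks at $(0,P)$
\[
A_K(\cM)={}^K\psi_{-\delta_{K\setminus J}}{}^\Lambda\widetilde V_{\boldsymbol a}\cM\ \subset\ B_K(\cM)={}^K\!\Gr^V\,{}^\Lambda V_{\boldsymbol a}\cM .
\]
These functors are exact and their values are strict, i.e., without $\lambda$-torsion \cite[Lemma 4.11, Proposition 4.15]{M22}. We omit $\cM$ if $\cM=\gE$. By definition, the coefficient module of $dz_J$ in $\cW(E)_Q$ is $M_m/\lambda M_m$, where
\[
M_i=\bigl\{s\in A_\emptyset\ \big|\ s\text{ maps to }W(K_j)_{k(J,K_j)}A_{K_j}\text{ for }j\leq i\bigr\}.
\]
We denote reduction modulo $\lambda$ by a bar. We must check that it commutes with this construction.

The quotient $B_K(\gE[*H]/\gE)$ is strict. So $\overline B_K$ embeds in $\overline B_K(\gE[*H])=\cP_{\one_J}E/\sum_{i\in K}\cP_{\one_J-\epsilon\one_i}E$. The module $B_\emptyset$ is the image of $B_\emptyset(\gE[!H])$. By \cite[\S4.2.1]{M22}, it equals $\sum_{I\subset J}(\lambda\del)_I\cQ_{(1-\epsilon)\one_{J\setminus I}}\cE$. Hence $e_P\overline B_K=I_{J,K}$, and the map to $\gE^0$ is as stated.

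By the definition of $\widetilde V$, the quotient $B_K/A_K$ is an extension of submodules of strict modules of the following kind: finite sums of generalized eigenspaces of operators $\lambda z_i\del_i$, whose eigenvalues do not vanish at $\lambda=0$. So this quotient is strict, and $e_P$ kills its reduction. Thus $e_P\overline A_K=I_{J,K}$.

The filtrations $W(K_j)$ $(j\leq i)$ of $A_{K_i}$ are obtained by applying an exact functor to filtrations by mixed twistor submodules \cite[Lemma 4.9, Proposition 4.15]{M22}. So the quotients by their steps, and by sums and intersections of their steps, are strict. In particular, $W(K_i)$ reduces to the monodromy weight filtration of $\overline A_{K_i}$.

Set $A=A_{K_{i+1}}$ and $W=W(K_{i+1})_{k(J,K_{i+1})}A$. By \cite[Lemma 4.19]{M22}, the image of $M_i$ in $A$ is $W'=\bigcap_{j\leq i}W(K_j)_{k(J,K_j)}A$. Therefore
\[
0\to M_{i+1}\to M_i\to A/W\to A/(W+W')\to0
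\]
is an exact sequence of strict modules. It remains exact modulo $\lambda$. The description follows by induction on $i$.

Finally, let $j\leq\ell$ and $j\notin J$. The inclusion $I_J\subset I_{J\cup\{j\}}$ induces the zero map to $I_{J\cup\{j\},K}$ if $j\in K$. Otherwise it induces a map $I_{J,K}\to I_{J\cup\{j\},K}$ commuting with the $f_i$, which preserves $W(K)$. This proves the last claim.
\qed

\subsection{Proof of Theorem \ref{thm;L2}}

By (\ref{eq;nest}), the kernels of $e_P$ in the stalks $\DR(\gE^0)_P$ form a subcomplex of sheaves. So do the kernels of $e_{p(Q)}$ in the stalks $\cL(E)_Q$. Both are acyclic by Lemma \ref{lem;acyclic}. Let $\cF_1$ and $\cF_2$ be the respective quotients.

For $Q\in\widehat X$, let $P=p(Q)$ and let $E'$ be the tame model at $P$. Let $\cF_Q\subset(p^{-1}\cF_1\oplus\cF_2)_Q$ be the image of $e_P\cW(E')_Q$ under (\ref{eq;roof}). By Lemma \ref{lem;explicit}, the map onto this image is injective.

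We claim that the $\cF_Q$ are the stalks of a subsheaf $\cF$. Represent an element of $\cF_Q$ by a section $s$ of $\cW(E')$ near $Q$. Let $Q'$ be close to $Q$, set $P'=p(Q')$, and let $E''$ be the tame model at $P'$. The image of $s$ at $Q'$ equals that of $e_{P'}s$. By (\ref{eq;nest}), the nilpotent parts of $E'$ and $E''$ at $P'$ are both $E^{P'}$. We apply Lemma \ref{lem;explicit} at $Q'$ to $E'$ and to $E''$. It gives $e_{P'}\cW(E')_{Q'}=e_{P'}\cW(E'')_{Q'}$, compatibly with the maps to $\cL(E)$ and $\DR(\gE^0)$. This proves the claim.

We obtain morphisms $p^{-1}\cF_1\leftarrow\cF\to\cF_2$ of dg-modules over $p^{-1}\Omega_X^\bullet$. On the fibre $p^{-1}(P)$, this diagram is the direct summand cut out by $e_P$ in the diagram (\ref{eq;roof}) for $E'$. By proper base change, both morphisms become isomorphisms after $Rp_*$. Hence
\[
\DR(\gE^0)\simeq\cF_1\simeq Rp_*\cF\simeq Rp_*\cF_2\simeq\cC_{L^2}(E).
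\]
This proves Theorem \ref{thm;L2}.\qed

\section{Hard Lefschetz Theorem}

We prove Theorem \ref{thm;HL} by induction on the dimension $n$ of the support. The case $n=0$ is trivial.

\begin{assumption}\label{ass}
Throughout this section, Theorem {\rm\ref{thm;HL}} holds for supports of dimension less than $n$.
\end{assumption}

\subsection{Irregular values and fibrations}

\begin{lem}\label{lem;fibration}
Let $X$ be a compact connected K\"ahler manifold of dimension $n\geq2$. Let $\phi$ be a meromorphic $1$-form on $(X,H)$ which is locally $d\ga$ plus a logarithmic form, with $\ga$ meromorphic. Suppose that $\phi$ is not logarithmic. Then there is a meromorphic map $g$ from $X$ to a compact K\"ahler manifold such that $0<\dim g(X)<n$.
\end{lem}
\pf
Suppose not. Then all meromorphic functions on $X$ are constant, and the Albanese image of $X$ has dimension $0$ or $n$.

In the first case, $H^1(X,\cO_X)=0$. A meromorphic function with logarithmic differential is holomorphic. So the local functions $\ga$ define a non-zero global section of $\cO_X(*H)/\cO_X$. It lifts to a non-constant meromorphic function, which is a contradiction.

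In the second case, there are holomorphic $1$-forms $\alpha_1,\dots,\alpha_n$ which are generically independent. The coefficients of $\phi$ in this basis are meromorphic functions, hence constants. So $\phi$ is holomorphic, which is again a contradiction.
\qed

\subsection{The fibred normal crossing case}

\begin{prop}\label{prop;fibred}
Let $X$ be a compact connected K\"ahler manifold of dimension $n$, and let $E$ be unramifiedly good wild on $(X,H)$. Suppose that there is a morphism $g:X\to B$ to a K\"ahler manifold with $0<\dim g(X)<n$. Then every K\"ahler class on $X$ polarizes $\sH(\gT(E))$.
\end{prop}
\pf
Set $\cT=\gT(E)$. Let $\omega$ and $\omega_B$ be K\"ahler classes on $X$ and $B$.

\emph{Purity.} By Proposition \ref{prop;Saito}, Theorem \ref{thm;HL} holds for $(g,\cT,\omega)$. Assumption \ref{ass} applies to the primitive parts of the $g^b_\dagger\cT$ and to $\omega_B$. Thus $\bigoplus_{a,b}\sH^a(g^b_\dagger\cT)$ is a polarized bi-graded Lefschetz twistor structure for $L_{\omega_B}$ and $L_\omega$. By \S\ref{subsection;Leray}, $\sH^j(\cT)$ is pure of weight $j$.

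\emph{One polarizing class.} With its total grading, the bi-graded structure is polarized by $L_{\omega_B}+L_\omega$ \cite[\S2.1]{Sab05}. Choose a splitting of the Leray filtration. Let $\delta_\epsilon$ act by $\epsilon^{b/2}$ on the summand of index $b$. Conjugation $A\mapsto\delta_\epsilon^{-1}A\delta_\epsilon$ multiplies a component which raises $b$ by $k$ by the factor $\epsilon^{-k/2}$. Hence, as $\epsilon\to0$, the operator and the pairing
\[
\delta_\epsilon^{-1}\bigl(L_{g^*\omega_B}+\epsilon L_\omega\bigr)\delta_\epsilon,\qquad \cS(\delta_\epsilon\,\cdot\,,\delta_\epsilon\,\cdot\,)
\]
converge to $L_{\omega_B}+L_\omega$ and to the pairing of the bi-graded structure. Being polarized is an open condition. So the K\"ahler class $g^*\omega_B+\epsilon\omega$ polarizes $\sH(\cT)$ for small $\epsilon>0$.

\emph{All K\"ahler classes.} By purity, the push-forwards of $\gE$ to a point are locally free. Their fibres at $\lambda=0$ are therefore the spaces $H^{n+j}(X,\DR(\gE^0))$. On these, $L_\omega$ is a non-zero multiple of the cup product with $\omega\in H^1(X,\Omega^1_X)$. Theorem \ref{thm;L2} identifies them, compatibly with this cup product, with the $L^2$-cohomology groups of $\delbar+\theta$. These groups are thus finite dimensional, so they are represented by harmonic forms.

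There is a complete Poincar\'e like K\"ahler form $\widetilde\omega$ which differs from a smooth representative of $\omega$ by $\delbar$ of a bounded $(1,0)$-form (see \S\ref{subsection;harmonic}). The two forms act in the same way on $L^2$-cohomology. By completeness, the harmonic forms for $\widetilde\omega$ are exactly the $L^2$-forms killed by the Laplacian. By the K\"ahler identities, they are preserved by $\widetilde\omega\wedge$ and by its adjoint. Hence $L_\omega^j:\sH^{-j}(\cT)\to\sH^j(\cT)$ is bijective at $\lambda=0$. As a morphism of pure twistor structures of the same weight, it is an isomorphism.

This holds for every K\"ahler class. So the primitive parts vary continuously over the K\"ahler cone, and their Hermitian forms are non-degenerate. The cone is connected, and the forms are positive at one point. Therefore they are positive everywhere.
\qed

\subsection{Reduction to the normal crossing case}

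Let $(X,\omega)$ be K\"ahler. Let $\pi:\Zt\to X$ be a morphism from a compact connected manifold of dimension $n$, generically finite onto its image $Z$. Suppose that there is an effective divisor $D$ on $\Zt$ such that $\cO(-D)$ is $\pi$-ample. We set $\xi=\pi^*\omega$ and $\eta=-c_1(\cO(D))$. Then $\xi+\epsilon\eta$ is K\"ahler for small $\epsilon>0$.

Let $\Tt$ be the polarized module of a good wild harmonic bundle on $\Zt$. Let $\cT_Z$ be the component of $\pi^0_\dagger\Tt$ with strict support $Z$. All other components of the $\pi_\dagger^b\Tt$ have supports of dimension less than $n$. In particular, $\cT_Z$ is killed by $L_\eta$, so it inherits a polarization.

\begin{prop}\label{prop;descent}
If every K\"ahler class on $\Zt$ polarizes $\sH(\Tt)$, then $\omega$ polarizes $\sH(\cT_Z)$.
\end{prop}
\pf
By \S\ref{subsection;Leray}, $\sH(\cT_Z)$ is a direct summand of $\sH(\Tt)$, so it is pure. Let $\cK$ be given by Proposition \ref{prop;Gysin}. Part (ii) of that proposition applies, by Assumption \ref{ass}. For $c<0$, the operator $L_\eta=-\del_1\del_2$ is injective on $\Gr^C_c\sH(\Tt)$. Hence
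\begin{equation}\label{eq;onto}
\del_1:\Gr^C_{c-1}\sH(\cK)\to\Gr^C_c\sH(\Tt)\quad\text{is surjective for }c<0 .
\end{equation}

To prove the Lefschetz property, we may work with the underlying $\cD$-modules. Choose decompositions of $\pi_\dagger\Xi(\cK)$ and $\pi_\dagger\Xi(\Tt)$ into shifted cohomology modules. They decompose the cohomology compatibly with $L_\xi$. By Assumption \ref{ass}, the summand coming from $\pi_\dagger^b\cK$ consists of strings of centre $b$.

Let $q:\pi_\dagger\Xi(\Tt)\to\Xi(\cT_Z)$ be the projection. The restriction of $q\del_1$ to $\pi^b_\dagger\Xi(\cK)[-b]$ is an extension class of degree $b+1$ between $\cD_X$-modules. It vanishes for $b\leq-2$. Since $q$ is split surjective, (\ref{eq;onto}) gives $\Gr^C_c\sH(\cT_Z)=0$ for $c<0$.

For $\sH(\Tt)$, the quantity (\ref{eq;centre}) is zero. By Assumption \ref{ass}, the summands other than $\sH(\cT_Z)$ contribute $\sum_b b\,\rank\sH(\pi^b_\dagger\Tt)$ to it. This is also zero, because $\pi_\dagger^{-b}\Tt\simeq\pi_\dagger^b\Tt$. So (\ref{eq;centre}) vanishes for $\sH(\cT_Z)$, and $\Gr^C_c\sH(\cT_Z)=0$ for $c>0$ as well. This is the Lefschetz property.

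Now every $\sH(\pi^b_\dagger\Tt)$ has the Lefschetz property for $\omega$. So $C_\bullet$ is the Leray filtration, and $\Gr^C_0\sH(\Tt)=\sH(\pi^0_\dagger\Tt)$ with its pairing. Thus $\sH(\cT_Z)$ is an orthogonal summand of the $L_\eta$-primitive part of $\Gr_0^C\sH(\Tt)$. That part is polarized by $L_\xi$, by Proposition \ref{prop;Gysin} (ii).
\qed

\subsection{End of proof of Theorem \ref{thm;HL}}

We may assume that $\cT$ has weight $0$ and an irreducible strict support $Z$ of dimension $n$. By Proposition \ref{prop;Saito}, we may assume that $f(Z)$ is a point. Then $Z$ is compact.

By Theorem \ref{thm;M11}, $\cT$ comes from a harmonic bundle $E$ which is good wild on a projective modification $Z_1$ of $Z$. We resolve a Galois closure of the spectral covering of $E$. This gives a compact K\"ahler manifold $Z_2$, generically finite over $Z_1$ and with normal crossing boundary, on which the eigenvalues of $\theta$ are single-valued meromorphic $1$-forms. Goodness is preserved by such a pull back. Each eigenvalue is locally $d\ga$ plus a logarithmic form, and it determines $\ga$ modulo holomorphic functions. So the irregular values are single-valued, and $E$ is unramifiedly good wild on $Z_2$.

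By Lemma \ref{lem;fibration}, one of the following holds:
\begin{itemize}
\item $n=1$;
\item $E$ is tame on $Z_2$;
\item $Z_2$ has a meromorphic map $g$ to a compact K\"ahler manifold with $0<\dim g(Z_2)<n$.
\end{itemize}
Let $Z_2\to Z'\to Z$ be the Stein factorization. By Hironaka's theorems, there is a composition $\Zt\to Z'$ of blow ups with nowhere dense centres such that $\Zt$ is smooth and dominates $Z_2$, the boundary has simple normal crossings, and $g$ becomes holomorphic in the third case. Such a composition has an effective divisor $D$ with $\cO(-D)$ relatively ample. Since $Z'\to Z$ is finite, $\cO(-D)$ is relatively ample for $\pi:\Zt\to X$.

Let $\Tt=\gT(\pi^*E)$. Every K\"ahler class on $\Zt$ polarizes $\sH(\Tt)$. In the three cases, this follows respectively from Theorem \ref{thm;M11} (i), from \cite[Theorem 6.4]{M22} and from Proposition \ref{prop;fibred}. By Proposition \ref{prop;descent}, $\omega$ polarizes $\sH(\cT_Z)$.

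Generically, $E$ is an orthogonal summand of $\pi_*\pi^*E$. By Theorem \ref{thm;M11} (ii), $\cT$ is an orthogonal summand of $\cT_Z$. Hence $\omega$ polarizes $\sH(\cT)$. Finally, $\cT$ is a summand of $\pi_\dagger\Tt$, and $f\circ\pi$ is constant. So $f^j_\dagger\cT$ is the push-forward of $\sH^j(\cT)$ by the inclusion of the point $f(Z)$, compatibly with $L_\omega$ and $\cS$, as in the proof of \cite[Theorem 6.2]{M22}. This completes the induction.\qed

\section{Pluri-harmonic metrics}

Let $X$ be a compact connected K\"ahler manifold of dimension $n$. Let $(V,\nabla)$ be a good meromorphic flat bundle of rank $r$ on $(X,H)$. By \cite{Cor}, we may assume that $H\neq\emptyset$.

\subsection{Stokes structures and adapted metrics}\label{subsection;Stokes}

We recall some facts from \cite[Chapters 2--4]{M11} and \cite{Sab13}. Fix $e$ such that $V$ becomes unramified near every point after the substitution $z_i=\zeta_i^e$ $(i\leq\ell)$. All local notions below are defined on this covering, whose coordinates are again denoted by $z_i$. We write $z_j=\exp(-y_j+\sqrt{-1}x_j)$ for $j\leq\ell$.

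Let $\varpi$ be the oriented real blow up along $H$, and let $\sL$ be the local system of flat sections. Let $\cI$ be the good set of irregular values at $P$, normalized so that flat sections behave like $e^\ga$. For $Q\in\varpi^{-1}(P)$, we write $\gb<_Q\ga$ if $\Real(\gb-\ga)\leq-\epsilon|z^{-\vm(\ga,\gb)}|$ near $Q$ for some $\epsilon>0$.

The graded pieces $\Gr_\ga$ of the Stokes filtration are local systems near $\varpi^{-1}(P)$. At each $Q$, there is a splitting $\sigma:\bigoplus\Gr_{\ga,Q}\simeq\sL_Q$. Two splittings differ by $1+\sum_{\gb<_Q\ga}S_{\gb\ga}$, where $S_{\gb\ga}:\Gr_{\ga,Q}\to\Gr_{\gb,Q}$. A frame made of sections $e^{-\ga}\sigma(v)$, $v\in\Gr_\ga$, differs from a meromorphic frame by a matrix which has moderate growth together with its inverse.

\begin{df}\label{df;adapted}
A metric $h$ of $V_{|X\setminus H}$ is adapted if the following holds near each $Q$, for flat sections $v=\sigma(\sum v_\ga)$. The ratio of $|v|_h^2$ and $\sum_\ga e^{2\Real\ga}|v_\ga|^2$, and its inverse, are $O(\prod_{i\leq\ell}|z_i|^{-\epsilon})$ for every $\epsilon>0$, uniformly in $v$.
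\qed
\end{df}

This does not depend on $\sigma$, and it is preserved by modifications of $(X,H)$. Let $\cP\cE^1$ be the meromorphic flat bundle of moderate sections of a good wild harmonic bundle. It is good, and the metric is adapted to it if and only if the harmonic bundle is $\iR$-wild. Both conditions say that the growth filtration is the Deligne--Malgrange filtration \cite[Chapters 8, 16]{M11}.

We call $c\subset\cI$ a \emph{cluster} if $\vm(\ga,\ga')\lneq\vm(\ga,\gb)$ for all distinct $\ga,\ga'\in c$ and all $\gb\notin c$. The $c\times c$ blocks of the transition matrices between splittings define a local system $\Gr_c$, with a Stokes structure indexed by $c$. A splitting $\sigma$ induces a splitting $\sigma_c$ of $\Gr_c$.

For $J\subset\{1,\dots,\ell\}$, write $\ga\sim_J\gb$ if $\ga-\gb$ has no pole along $z_j=0$ for $j\in J$. The classes $d$ of $\sim_J$ are clusters. At a nearby point where exactly the $z_j$ $(j\in J)$ vanish, the graded pieces are the $\Gr_d$. Over such a point, $\sigma\circ\bigoplus\sigma_d^{-1}$ is a splitting at the points near $Q$.

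\subsection{Some formulas}

Let $d^c=\sqrt{-1}(\delbar-\del)$. For a $1$-form $a$, set $a^c=\sqrt{-1}(a^{0,1}-a^{1,0})$. Regarding a metric $h$ as a matrix in a flat frame, we obtain $\End(V)$-valued forms
\[
\vartheta_h=h^{-1}dh,\qquad G(h)=\nabla\vartheta_h^c .
\]
The form $\vartheta_h$ is self-adjoint, and the Higgs field is $-\vartheta_h^{1,0}/2$. The metric is pluri-harmonic if and only if $G(h)=0$. For a K\"ahler form $\omega$, the equation $\Lambda G(h)=0$ says that the equivariant map to $GL(r)/U(r)$ given by $h$ is harmonic.

The $(1,1)$-part of $G=G(h)$ is self-adjoint, and $(G^{2,0})^\dagger=-G^{0,2}$. So, for $n\geq2$, the Hodge--Riemann relations give
\begin{equation}\label{eq;HR}
-\tr(G\wedge G)\wedge\omega^{n-2}\geq c_n|G|^2_h\,\omega^n\quad\text{if }\Lambda G=0,
\end{equation}
with $c_n>0$. For an $h$-self-adjoint endomorphism $s$, differentiation of $hs=s^*h$ gives
\begin{equation}\label{eq;change}
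(\nabla s)^\dagger=\nabla s+[\vartheta_h,s],\qquad\text{and}\qquad\vartheta_{hs}-\vartheta_h=s^{-1}(\nabla s)^\dagger\quad\text{if }s>0 .
\end{equation}

\begin{lem}\label{lem;BC}
Let $h_t=h_0e^{tu}$ with $u$ self-adjoint, and $G_t=G(h_t)$. Set $q_t=\tr\bigl(\nabla u\wedge((\nabla u)^\dagger)^c\bigr)$, where the adjoint is taken for $h_t$. Then
\begin{align}
\tfrac12dd^c|u|^2&=\tr\bigl(u(G_1-G_0)\bigr)+\int_0^1q_t\,dt,\label{eq;BC1}\\
\tr G_1^2-\tr G_0^2&=2\,dd^c\Bigl(\tr(uG_0)-\int_0^1(1-t)\,q_t\,dt\Bigr).\label{eq;BC2}
\end{align}
Moreover, $\Lambda q_t=|\nabla u|^2_{h_t}$ and $|q_t|\leq C|\nabla u|^2_{h_t}$, if norms are normalized by $\Lambda(d\phi\wedge d^c\phi)=|d\phi|^2$.
\end{lem}
\pf
The $t$-derivative of $\vartheta_t$ is $\nabla u+[\vartheta_t,u]=(\nabla u)^\dagger$. Hence
\[
\tr(u\dot G_t)=d\tr(u\dot\vartheta_t^c)-q_t=\tfrac12dd^c|u|^2-q_t,
\]
which gives (\ref{eq;BC1}). Set $D=h_t^{-1}\circ d^c\circ h_t$. Then $D^2=0$, $G_t=\nabla D+D\nabla$ and $\dot\vartheta^c_t=Du$. So $\nabla G_t=DG_t=0$, and the $t$-derivative of $\tr G_t^2$ is $2d\tr(Du\wedge G_t)=2dd^c\tr(uG_t)$. Integrating, and using the formula for $\tr(u\dot G_t)$, we obtain (\ref{eq;BC2}). The last claim is immediate.
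\qed

\subsection{Construction of an initial metric}

\subsubsection{Statement}

\begin{prop}\label{prop;initial}
There is an adapted metric $h_0$, with $\vartheta_{h_0}$ of moderate growth, such that $G(h_0)$ is bounded and $G(h_0)=\nabla\gamma$ for a bounded $\End(V)$-valued $1$-form $\gamma$.
\end{prop}

We consider pairs $(h,\Phi)$ of a metric and a $C^\infty$-endomorphism, on subsets of $X\setminus H$. A pair is \emph{admissible} if $G(h)$ and $\vartheta_h^c-\nabla\Phi$ are bounded. Two pairs are \emph{close} if the metrics are mutually bounded, and $\vartheta_h-\vartheta_{h'}$ and $\Phi-\Phi'$ are bounded. We shall construct a global admissible pair. Then $\gamma=\vartheta^c_h-\nabla\Phi$ is the required primitive.

\subsubsection{Gluing}

\begin{lem}\label{lem;glue}
Let $\chi_\nu$ be a finite partition of unity. Let $(h_\nu,\Phi_\nu)$ be admissible pairs defined near the supports of the $\chi_\nu$, with mutually bounded metrics. Suppose that, for some function $0<\rho\leq1$,
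\[
h_\nu^{-1}h_\mu-1,\quad\vartheta_\nu-\vartheta_\mu,\quad\Phi_\nu-\Phi_\mu\ \text{ are }O(\rho^2),\qquad d\chi_\nu,\quad dd^c\chi_\nu\ \text{ are }O(\rho^{-1}).
\]
Then $(h,\Phi)=(\sum\chi_\nu h_\nu,\sum\chi_\nu\Phi_\nu)$ is admissible, and it is close to $(h_\mu,\Phi_\mu)$ on the support of $\chi_\mu$.
\end{lem}
\pf
Set $t_\nu=h^{-1}h_\nu$. Then $t_\nu-1=O(\rho^2)$ and $\sum\chi_\nu t_\nu=1$. We have
\[
\vartheta_h-\vartheta_\mu=\sum_\nu\bigl(d\chi_\nu\,(t_\nu-1)+\chi_\nu t_\nu(\vartheta_\nu-\vartheta_\mu)\bigr)=O(\rho).
\]
By (\ref{eq;change}), $\nabla t_\nu=O(\rho)$. Apply $a\mapsto\nabla a^c$ to the displayed identity. Every term is bounded, because $\nabla(\vartheta_\nu^c-\vartheta_\mu^c)=G(h_\nu)-G(h_\mu)$. So $G(h)$ is bounded. Finally,
\[
\nabla\Phi=\sum\chi_\nu\nabla\Phi_\nu+\sum d\chi_\nu(\Phi_\nu-\Phi_\mu)=\vartheta_h^c+O(1).
\]
This proves the lemma.\qed

\subsubsection{Standard pairs}

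Write the monodromy of $\Gr_\ga$ around $z_j=0$ as $T_j=U_j\exp(2\pi(B_j+N_j))$. Here $U_j$ is semisimple with eigenvalues of modulus one, $B_j$ is semisimple with real eigenvalues, $N_j$ is nilpotent, and all of them commute. Choose a Hermitian norm on the multivalued flat sections for which the $U_j$ are unitary and the $B_j$ are self-adjoint. On $\Gr_\ga$, we define a single-valued pair by
\begin{equation}\label{eq;model}
|v|_h^2=e^{2\Real\ga}\sum_{\vk\in\mathbb Z_{\geq0}^\ell}\Bigl|y^{\vk}N^{\vk}e^{\sum x_j(B_j+N_j)}v\Bigr|^2,\qquad\Phi=2\Image\ga+2\sum_jy_jB_j .
\end{equation}
The orthogonal sum over $\ga$ is called the \emph{model pair}.

The fields $y_j\del_{x_j}$ and $y_j\del_{y_j}$ are orthonormal for the Poincar\'e metric. They act on the finite tuple $(y^{\vk}N^{\vk}e^{\sum x_jN_j}v)_{\vk}$ by constant matrices. So if $\ga$ and the $B_j$ are omitted in (\ref{eq;model}), then $h^{-1}dh$ and $h^{-1}dd^ch$ are bounded. Since $d^c\Real\ga=d\Image\ga$ and $d^cx_j=dy_j$, the model pair is admissible, and
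\begin{equation}\label{eq;theta}
\vartheta_h=2d\Real\ga+2\sum B_j\,dx_j+O(1)\quad\text{on }\Gr_\ga .
\end{equation}
By (\ref{eq;model}) and (\ref{eq;theta}), other choices of the norms, the coordinates and the representatives $\ga$ give close pairs.

\begin{lem}\label{lem;decay}
Let $\gb<_Q\ga$ and $\vm=\vm(\ga,\gb)$. Suppose that $S:\Gr_{\ga,Q}\to\Gr_{\gb,Q}$ commutes with $T_j$ whenever $m_j=0$. Then, for the model pair, $S$, $[\vartheta_h,S]$ and $[\Phi,S]$ are $O(\exp(-\epsilon|z^{-\vm}|))$ near $Q$, for some $\epsilon>0$.
\end{lem}
\pf
$S$ commutes with $B_j$ and $N_j$ if $m_j=0$. So (\ref{eq;model}) gives $|S|\leq Ce^{\Real(\gb-\ga)}\prod_{m_j>0}y_j^r$. In the commutators, the terms $B_jdx_j$ and $y_jB_j$ with $m_j=0$ drop out. The other terms cost a factor which is at most polynomial in $|z^{-\vm}|$.
\qed

\vspace{.1in}
We call a splitting $\sigma$ \emph{invariant} if $\sigma_c$ commutes with $T_j$ for every $j$ and every class $c$ of $\sim_{\{j\}}$. A \emph{standard pair at $Q$} is the image of a model pair under an invariant splitting at $Q$.

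\begin{lem}\label{lem;standard}
Any two standard pairs at $Q$ are close near $Q$. If $Q'\in\varpi^{-1}(H)$ is sufficiently near $Q$, then a standard pair at $Q$ is close, near $Q'$, to a standard pair at $Q'$.
\end{lem}
\pf
Let $g=1+\sum S_{\gb\ga}$ compare two invariant splittings $\sigma,\sigma'$. If $m_j(\ga,\gb)=0$, then $S_{\gb\ga}$ is a component of $\sigma_c^{-1}\sigma'_c$ for a class $c$ of $\sim_{\{j\}}$. So it commutes with $T_j$. Transport by $g$ conjugates $\vartheta_h$ and $\Phi$. The first claim follows from Lemma \ref{lem;decay}.

Let $J$ be the set of $j\leq\ell$ with $z_j(Q')=0$, and let $d$ be a class of $\sim_J$. For $j\in J$, the class $d$ lies in a class $c$ of $\sim_{\{j\}}$. The monodromy $T_j$ preserves the Stokes filtration of $\Gr_c$, and $\sigma_d$ is induced by $\sigma_c$ on a subquotient. So $\sigma_d$ commutes with $T_j$. Hence $\sigma\circ\bigoplus\sigma_d^{-1}$ is invariant at $Q'$, and the operators $B_j,N_j$ $(j\in J)$ for $Q$ and for $Q'$ correspond. Near $Q'$, the functions $x_j,y_j$ $(j\notin J)$ and $\ga-\gb$ $(\ga,\gb\in d)$ are smooth across $H$. The second claim now follows from (\ref{eq;model}) and (\ref{eq;theta}).
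\qed

\subsubsection{Proof of Proposition \ref{prop;initial}}

\begin{lem}\label{lem;local}
There are a neighbourhood $U$ of $P$ and an admissible pair on $U\setminus H$ which is close to a standard pair near each $Q\in\varpi^{-1}(P)$.
\end{lem}
\pf
We use an induction on $|\cI|$. If $|\cI|=1$, we take the model pair. Otherwise let $\vm$ be the largest of the $\vm(\ga,\gb)$. Group together $\ga$ and $\gb$ when $\vm(\ga,\gb)\neq\vm$. This divides $\cI$ into at least two clusters $c$. By induction, $\sL'=\bigoplus\Gr_c$ has a pair $(h',\Phi')$ with the required properties.

On the universal covering of $\varpi^{-1}(P)$, the order between these clusters depends only on $t=\sum m_jx_j$. So does the corresponding partial Stokes filtration, which is thus a Stokes structure of one level in the variable $t$. Take an open interval of length slightly more than $\pi$ which contains exactly one Stokes direction of each pair of clusters. Over it, there is a unique splitting $\sL'\simeq\sL$ \cite[\S5]{Mal}. By uniqueness, it commutes with $T_j$ if $m_j=0$.

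We obtain splittings $g_\nu:\sL'\simeq\sL$ on finitely many sectors covering $U\setminus H$. These sectors restrict only the angles $x_j$ with $m_j>0$. Let $\chi_\nu$ be a subordinate partition of unity depending only on those angles. Then $d\chi_\nu$ and $dd^c\chi_\nu$ are $O(\sum_{m_j>0}y_j^2)$.

Let $\sigma'$ be a direct sum of invariant splittings of the $\Gr_c$ at $Q$. It commutes with $T_j$ if $m_j=0$. So Lemma \ref{lem;decay} applies to the components of $\sigma'^{-1}(g_\nu^{-1}g_\mu-1)\sigma'$. Its estimates persist for any pair close to the model pair. By compactness, after shrinking $U$, the pairs $g_{\nu*}(h',\Phi')$ satisfy the assumption of Lemma \ref{lem;glue} with $\rho=\exp(-\epsilon|z^{-\vm}|)$.

The glued pair is admissible. Near $Q$, it is close to the image of the model pair under $g_\nu\sigma'$. This splitting is invariant. Indeed, if $m_j=0$, both factors commute with $T_j$. If $m_j>0$, each class of $\sim_{\{j\}}$ lies in one cluster $c$, and $g_\nu$ induces the identity on $\Gr_c$.
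\qed

\vspace{.1in}
By Lemma \ref{lem;standard}, after shrinking $U$, the pair of Lemma \ref{lem;local} is close to a standard pair near every point of $\varpi^{-1}(U\cap H)$. The same holds for its translates by the Galois group of the ramified covering. Since $\varpi$ is proper, any two pairs with this property are close over compact subsets of their common domain in $X$.

We apply Lemma \ref{lem;glue} with $\rho=1$ twice. First we average over the Galois group, so that the local pairs descend. Then we glue them by a $C^\infty$ partition of unity on $X$, using any pair away from $H$. The result is admissible and locally close to standard pairs. So its metric $h_0$ is adapted, and $\vartheta_{h_0}$ has moderate growth. This proves Proposition \ref{prop;initial}.\qed

\subsection{Construction of a harmonic metric}\label{subsection;harmonic}

\subsubsection{K\"ahler form and normalization}

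Let $\omega_0$ be a K\"ahler form on $X$. Let $s_i$ be the canonical sections of the line bundles of the components of $H$, with Hermitian norms scaled to be very small. As usual, we set
\[
\tau=\sum_i\log(-\log|s_i|^2)\geq1,\qquad\omega=\omega_0-dd^c\tau,\qquad\Delta=\Lambda_\omega dd^c .
\]
Then $\omega$ is a complete Poincar\'e like K\"ahler form of finite volume. The function $\tau$ is integrable, and $d\tau$ and $dd^c\tau$ are bounded. We may arrange that $\omega\geq(1-\epsilon)\omega_0$ for a given $\epsilon>0$. The smallest eigenvalue of $\omega_0$ with respect to $\omega$ tends to $0$ near $H$. Hence there is a compact set $K\subset X\setminus H$ such that
\begin{equation}\label{eq;barrier}
\Delta\tau=\Lambda\omega_0-n\leq-\tfrac12\quad\text{outside }K .
\end{equation}

Let $\chi_k=\chi(\tau-k)$ be the usual compactly supported cut-off functions. The forms $d\chi_k$ and $dd^c\chi_k$ are uniformly bounded, and their supports leave every compact set. Therefore Stokes' formula holds for bounded forms with bounded differential.

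Let $h_0$ be given by Proposition \ref{prop;initial}. By the preceding remark, $\tr G(h_0)=d\tr\gamma$ is an exact real $(1,1)$-current on $X$. So it equals $-dd^c\phi$, with $\phi$ smooth outside $H$. Since $\pm dd^c\phi\leq C(\omega_0-dd^c\tau)$, the functions $\pm\phi-C\tau$ are quasi-pluri-subharmonic on $X$. Thus $\phi=O(\tau)$.

We replace $h_0$ by $h_0e^{\phi/r}$, which is again adapted. This replaces $G_0=G(h_0)$ and $\gamma$ by their trace-free parts. Hence we may assume that $\tr G_0=0$.

\subsubsection{Flat subbundles}

\begin{lem}\label{lem;sub}
Let $V'\subset V_{|X\setminus H}$ be a flat subbundle, with $h_0$-orthogonal projector $\Pi$. If $\nabla\Pi$ is $L^2$, then $V'$ extends to a meromorphic flat subbundle of $V$.
\end{lem}
\pf
We have $\nabla\Pi=\Pi\vartheta_{h_0}(1-\Pi)$, by (\ref{eq;change}) and the flatness of $V'$. For a local flat generator $s$ of $\det V'$, it follows that
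\[
dd^c\log|s|^2=d\tr(\Pi\vartheta_{h_0}^c)=\tr(\Pi G_0)+\tr\bigl(\nabla\Pi\wedge((\nabla\Pi)^\dagger)^c\bigr).
\]
Near a smooth point of $H$, this form is integrable on almost every disc of a family of transversal discs, by Fubini's theorem. Fix such a disc, with coordinate $z$. Multiply $s$ by a power $z^\alpha$ to make it single-valued. The mean of $\log|s|$ over the circle $|z|=e^{-y}$ has integrable second derivative in $y$, so it is $O(y)$.

Let $s_I$ be the Pl\"ucker coordinates of $s$ in a meromorphic frame, and suppose that $s_{I_0}\not\equiv0$. Since $h_0$ is adapted, the mean of $\log\max_I|s_I|$ is $O(y)$. The mean of $\log|s_{I_0}|$ is convex in $y$ and at most $Cy$. So it has bounded slope, and $s_{I_0}$ has no zero in a smaller punctured disc. The mean of $\log^+|s_I/s_{I_0}|$ is therefore $O(y)$. By the sub-mean value inequality, $s_I/s_{I_0}$ has moderate growth. Thus it is meromorphic on the disc.

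By Levi's extension theorems \cite[Chapter 1]{Siu}, the Pl\"ucker ratios extend meromorphically across the smooth part of $H$, and then across its singular locus. They define the required extension of $V'$.
\qed

\subsubsection{Exhaustion}

\begin{prop}\label{prop;harmonic}
Suppose that $V$ is simple. Then there is a metric $h=h_0e^u$ such that $\Lambda G(h)=0$, $|u|=O(\tau)$, and $\int_0^1|\nabla u|^2_{h_0e^{tu}}\,dt$ is integrable on $X\setminus H$.
\end{prop}
\pf
Let $X_j\supset K$ be sublevel sets of $\tau$, with smooth boundary, which exhaust $X\setminus H$. The Dirichlet problem for equivariant harmonic maps is solvable \cite{Ham,Cor92}. So there are metrics $h_0e^{u_j}$ on $X_j$ with $\Lambda G=0$ and $u_j=0$ on the boundary. The function $\tr u_j$ is harmonic, hence zero.

Since $|d|u_j||\leq|\nabla u_j|_{h_0e^{tu_j}}$, formula (\ref{eq;BC1}) gives $\Delta|u_j|\geq-C$ in the weak sense. Set $m_j=\sup_K|u_j|$. By (\ref{eq;barrier}) and the maximum principle,
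\begin{equation}\label{eq;C0}
|u_j|\leq m_j+2C\tau .
\end{equation}
We integrate the trace of (\ref{eq;BC1}). As $d|u_j|^2=0$ on the boundary, we obtain
\begin{equation}\label{eq;energy}
\int_{X_j}\int_0^1|\nabla u_j|^2_{h_0e^{tu_j}}\,dt\ \leq\ C\int_{X_j}|u_j|\ \leq\ C'(m_j+1).
\end{equation}
Suppose that $m_j$ is bounded along a subsequence. By (\ref{eq;C0}) and the interior estimates for harmonic maps \cite{Cheng}, a further subsequence converges smoothly on compact sets. The limit has the required properties, by Fatou's lemma.

It remains to exclude the case $m_j\to\infty$. We follow \cite[\S5]{Sim88}. For $v_j=u_j/m_j$, the estimate (\ref{eq;energy}) becomes
\[
\int_{X_j}\int_0^{m_j}\bigl|e^{tv_j/2}(\nabla v_j)e^{-tv_j/2}\bigr|^2_{h_0}\,dt\leq C''.
\]
A subsequence converges to some $v$, weakly in $W^{1,2}_{\rm loc}$, strongly in $L^2_{\rm loc}$ and almost everywhere. By (\ref{eq;C0}), $|v|\leq1$. Since $\sup_K|v_j|=1$ and $\Delta|v_j|\geq-C/m_j$, the mean value inequality gives $v\neq0$. By lower semicontinuity,
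\[
\int_{X\setminus H}\int_0^\infty\bigl|e^{tv/2}(\nabla v)e^{-tv/2}\bigr|^2_{h_0}\,dt\leq C''.
\]
So $\nabla v$ is $L^2$, and it maps each eigenspace of $v$ to the sum of the eigenspaces with strictly smaller eigenvalues. In particular $d\tr v^k=0$ for all $k$, and the eigenvalues are constant. They are not all equal, since $\tr v=0$ and $v\neq0$.

Let $\Pi$ be the projector for the smallest eigenvalue $\mu$. It is a polynomial in $v$, so $\nabla\Pi$ is $L^2$. From $(v-\mu)\Pi=0$ and $(\nabla v)\Pi=0$, we obtain $(1-\Pi)\nabla\Pi=0$. Thus the image of $\Pi$ is locally constant in flat frames. By Lemma \ref{lem;sub}, it extends to a non-trivial proper meromorphic flat subbundle. This contradicts the simplicity of $V$.
\qed

\subsection{End of proof of Theorem \ref{thm;metric}}

\paragraph{Existence}
We may assume that $V$ is simple. Let $h$ be given by Proposition \ref{prop;harmonic}. It is adapted, because $|u|=O(\tau)$. If $n=1$, then $G(h)=0$ already.

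Suppose that $n\geq2$. By Lemma \ref{lem;BC} and Proposition \ref{prop;harmonic}, $\tr G(h)^2=\tr G_0^2+dd^cR$ for an integrable form $R$. We also have $\tr G_0^2=d\tr(\gamma\wedge G_0)$. Hence
\[
\int\chi_k\tr G(h)^2\wedge\omega^{n-2}=\int\bigl(-d\chi_k\wedge\tr(\gamma\wedge G_0)+dd^c\chi_k\wedge R\bigr)\wedge\omega^{n-2}\longrightarrow0\quad(k\to\infty).
\]
By (\ref{eq;HR}), we obtain $G(h)=0$.

\paragraph{Wildness}
Let $h$ be any adapted pluri-harmonic metric. Consider the Euclidean ball of radius $\frac12\min_{i\leq\ell}|z_i|$ around a point $z$. Comparing $h$ with the metric of Proposition \ref{prop;initial}, we see that the image of this ball in $GL(r)/U(r)$ has diameter of moderate growth in $z$. By Cheng's gradient estimate \cite{Cheng}, the Higgs field has moderate growth. So its spectral variety is meromorphic. By \cite[Corollary 15.2.6]{MTM}, the harmonic bundle becomes good wild on a projective modification. There the metric is still adapted, so the harmonic bundle is $\iR$-wild.

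\paragraph{Semisimplicity}
Suppose that $V$ has an adapted pluri-harmonic metric. Let $\iota:V'\to V$ be the inclusion of a simple meromorphic flat subbundle. Then $V'$ is good, so it also has an adapted pluri-harmonic metric. We regard $\iota$ as a flat section of the harmonic bundle $\Hom(V',V)$, with form $\vartheta$. On any holomorphic disc with coordinate $x+\sqrt{-1}y$, the equation $G=0$ gives
\[
(\del_x^2+\del_y^2)|\iota|^2=|\vartheta_x\iota|^2+|\vartheta_y\iota|^2,\qquad\text{while}\qquad d|\iota|^2=\langle\vartheta\iota,\iota\rangle .
\]
By the Cauchy--Schwarz inequality, $\log|\iota|$ is pluri-subharmonic.

Since $\iota$ preserves the Stokes filtrations, $|\iota|=O(\prod|z_i|^{-\epsilon})$ for every $\epsilon>0$. By Lemma \ref{lem;bounded} (i), $\log|\iota|$ extends to a pluri-subharmonic function on $X$. So it is constant, and $\vartheta\iota=0$. This means that the adjoint $\iota^\dagger$ is flat. It has moderate growth, so it is meromorphic. Then $(\iota^\dagger\iota)^{-1}\iota^\dagger$ splits $\iota$. By induction on the rank, $V$ is semisimple. Theorem \ref{thm;metric} is proved.\qed

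\section{Semisimple holonomic $\cD$-modules}

\subsection{The correspondence}

An irreducible compact complex space is in class $\cC$ if it is the image of a compact K\"ahler manifold. By \cite{Var} and Hironaka's theorems, every modification of such a space is dominated by a projective modification which is a K\"ahler manifold.

\begin{thm}\label{thm;corr}
Let $M$ be a holonomic $\cD$-module on a complex manifold. Suppose that its support is compact, with irreducible components in class $\cC$. Then $M$ is semisimple if and only if $M\simeq\Xi(\cT)$ for a polarizable $\iR$-wild pure twistor $\cD$-module $\cT$.
\end{thm}
\pf
We follow the proof of the projective case \cite[\S19.4]{M11}, with Theorem \ref{thm;metric} as the global input. Let $Z$ be an irreducible closed analytic subset of the support. It is in class $\cC$. Let $\Zt\to Z$ be a projective modification with $\Zt$ a K\"ahler manifold. Suppose that it is an isomorphism over a smooth Zariski open set $U$, and that the inverse image $\widetilde H$ of $Z\setminus U$ is a simple normal crossing hypersurface. We recall three facts which do not involve projectivity of $Z$.
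\begin{itemize}
\item Minimal extension $V\mapsto V_{\min}$ identifies meromorphic flat bundles on $(\Zt,\widetilde H)$ with the holonomic modules supported in $Z$ which are smooth on $U$ and have no non-zero submodule or quotient supported in $Z\setminus U$. Simple objects correspond.
\item Multiplying the irregular values by $T>0$, while keeping the Stokes filtrations, defines an auto-equivalence $V\mapsto V^{(T)}$ of good meromorphic flat bundles. It commutes with pull back \cite[Chapter 4]{M11}.
\item Let $\cT$ have strict support $Z$ and correspond to a good $\iR$-wild harmonic bundle on $(\Zt,\widetilde H)$. Then $\Xi(\cT)=\bigl((\cP\cE^1)^{(1/2)}\bigr)_{\min}$ \cite[Chapters 11, 12, 19]{M11}.
\end{itemize}

Let $\cT$ be as in the third item. Its metric is adapted to $\cP\cE^1$, so $\cP\cE^1$ is semisimple by Theorem \ref{thm;metric}. Hence $\Xi(\cT)$ is semisimple. The decomposition by strict supports gives the ``if'' part.

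Conversely, let $M$ be simple with support $Z$. For suitable $U$ and $\Zt$, we have $M=V_{\min}$ with $V$ simple. By \cite{Ked}, after a further modification we may assume that $V$ is good. (To obtain goodness in the sense of \cite{M11}, we resolve the turning points of both $V$ and $\End V$.) By Theorem \ref{thm;metric}, $V^{(2)}$ has an adapted pluri-harmonic metric. After one more modification, the harmonic bundle is good and $\iR$-wild, and $\cP\cE^1=V^{(2)}$. The polarized module $\cT$ given by Theorem \ref{thm;M11} (ii) satisfies $\Xi(\cT)=V_{\min}=M$.
\qed

\subsection{Proof of Theorem \ref{thm;Kas}}

By Theorem \ref{thm;corr}, we may write $M=\Xi(\cT)$ with $\cT$ polarized and $\iR$-wild. By Theorem \ref{thm;HL}, the $f^j_\dagger\cT$ are polarizable and $\iR$-wild. In particular they are strict, so $f_\dagger^jM=\Xi(f_\dagger^j\cT)$. This gives (b). The decomposition in (a) then follows from Deligne's criterion \cite{Del68}.

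Each component of the support of $f^j_\dagger M$ is the image of a compact analytic subset of $X$, so it is in class $\cC$. By Theorem \ref{thm;corr}, $f^j_\dagger M$ is semisimple. This proves (a).

Because $\cT$ is $\iR$-wild, its $V$-filtration specializes at $\lambda=1$ to the Kashiwara--Malgrange filtration of $M$. So $\Gr^W\psi_tM$ underlies a finite sum of the modules $\Gr_k^W\widetilde\psi_{t,u}\cT$. By definition, these are polarizable $\iR$-wild pure twistor $\cD$-modules, and they have compact support in $X$. Theorem \ref{thm;corr} gives (c).\qed

\begin{thebibliography}{99}

\bibitem{BB} O. Biquard, P. Boalch, {\em Wild non-abelian Hodge theory on curves}, Compos. Math. {\bf 140} (2004), 179--204.

\bibitem{Cheng} S.-Y. Cheng, {\em Liouville theorem for harmonic maps}, Proc. Sympos. Pure Math. {\bf 36} (1980), 147--151.

\bibitem{Cor} K. Corlette, {\em Flat $G$-bundles with canonical metrics}, J. Differential Geom. {\bf 28} (1988), 361--382.

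\bibitem{Cor92} K. Corlette, {\em Archimedean superrigidity and hyperbolic geometry}, Ann. of Math. {\bf 135} (1992), 165--182.

\bibitem{DM} G. Daskalopoulos, C. Mese, {\em Infinite energy maps and rigidity}, arXiv:2112.13961.

\bibitem{Del68} P. Deligne, {\em Th\'eor\`eme de Lefschetz et crit\`eres de d\'eg\'en\'erescence de suites spectrales}, Publ. Math. IH\'ES {\bf 35} (1968).

\bibitem{Del94} P. Deligne, {\em D\'ecompositions dans la cat\'egorie d\'eriv\'ee}, Proc. Sympos. Pure Math. {\bf 55}, Part 1 (1994), 115--128.

\bibitem{Ham} R. Hamilton, {\em Harmonic maps of manifolds with boundary}, Lecture Notes in Math. {\bf 471}, Springer, 1975.

\bibitem{JZ} J. Jost, K. Zuo, {\em Harmonic maps of infinite energy and rigidity results for representations of fundamental groups of quasiprojective varieties}, J. Differential Geom. {\bf 47} (1997), 469--503.

\bibitem{Kas} M. Kashiwara, {\em Semisimple holonomic $\cD$-modules}, Progr. Math. {\bf 160}, Birkh\"auser, 1998, 267--271.

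\bibitem{Ked} K. S. Kedlaya, {\em Good formal structures for flat meromorphic connections, III: Irregularity and turning loci}, Publ. RIMS {\bf 57} (2021); arXiv:1308.5259.

\bibitem{Mal} B. Malgrange, {\em La classification des connexions irr\'eguli\`eres \`a une variable}, Progr. Math. {\bf 37}, Birkh\"auser, 1983, 381--399.

\bibitem{M07} T. Mochizuki, {\em Asymptotic behaviour of tame harmonic bundles and an application to pure twistor $D$-modules I, II}, Mem. Amer. Math. Soc. {\bf 185} (2007).

\bibitem{M11} T. Mochizuki, {\em Wild harmonic bundles and wild pure twistor $D$-modules}, Ast\'erisque {\bf 340} (2011).

\bibitem{MTM} T. Mochizuki, {\em Mixed twistor $D$-modules}, Lecture Notes in Math. {\bf 2125}, Springer, 2015; arXiv:1104.3366.

\bibitem{M20} T. Mochizuki, {\em Kobayashi--Hitchin correspondence for analytically stable bundles}, arXiv:1712.08978.

\bibitem{M22} T. Mochizuki, {\em $L^2$-complexes and twistor complexes of tame harmonic bundles}, arXiv:2204.10443.

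\bibitem{Sab99} C. Sabbah, {\em Harmonic metrics and connections with irregular singularities}, Ann. Inst. Fourier {\bf 49} (1999), 1265--1291.

\bibitem{Sab05} C. Sabbah, {\em Polarizable twistor $\cD$-modules}, Ast\'erisque {\bf 300} (2005).

\bibitem{Sab09} C. Sabbah, {\em Wild twistor $\cD$-modules}, Adv. Stud. Pure Math. {\bf 54} (2009), 293--353.

\bibitem{Sab13} C. Sabbah, {\em Introduction to Stokes structures}, Lecture Notes in Math. {\bf 2060}, Springer, 2013.

\bibitem{Sai88} M. Saito, {\em Modules de Hodge polarisables}, Publ. RIMS {\bf 24} (1988), 849--995.

\bibitem{Sai90} M. Saito, {\em Decomposition theorem for proper K\"ahler morphisms}, Tohoku Math. J. {\bf 42} (1990), 127--147.

\bibitem{SZ} J. Shentu, C. Zhao, {\em $L^2$-representation of Hodge modules}, arXiv:2103.04030.

\bibitem{Sim88} C. Simpson, {\em Constructing variations of Hodge structure using Yang--Mills theory and applications to uniformization}, J. Amer. Math. Soc. {\bf 1} (1988), 867--918.

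\bibitem{Siu} Y.-T. Siu, {\em Techniques of extension of analytic objects}, Marcel Dekker, 1974.

\bibitem{Var} J. Varouchas, {\em K\"ahler spaces and proper open morphisms}, Math. Ann. {\bf 283} (1989), 13--52.

\end{thebibliography}

\end{document}
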